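\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}

\title[Asymptotic solitons of $\kappa$-solutions]{Asymptotic solitons of $\kappa$-solutions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the compact factors of the asymptotic shrinking solitons of $\kappa$-solutions in every dimension. We first show that the asymptotic soliton of a simply connected $\kappa$-solution is simply connected, and that each of its irreducible compact factors other than a round sphere splits off the solution itself. We then show that every product of round spheres occurs, both for a compact and for a noncompact $\kappa$-solution with positive curvature operator. As an application, we extend Perelman's universal noncollapsing constant from dimension three to all dimensions.
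\end{abstract}

\maketitle

\section{Introduction}

Perelman's analysis of $3$-dimensional singularities \cite{P1,P2} rests on the theory of $\kappa$-solutions, and this theory begins with their behavior as time tends to $-\infty$. We start with the definition.

\begin{defn}\label{def}
A \emph{$\kappa$-solution} is a complete, connected, nonflat Ricci flow $(M^n,g(t))_{t\in(-\infty,0]}$ which has nonnegative curvature operator, is $\kappa$-noncollapsed on all scales, and satisfies Hamilton's matrix Harnack inequality for ancient solutions.
\end{defn}

\emph{Remark:} Perelman assumes bounded curvature, which implies the Harnack inequality \cite{H2}. Following \cite{C3}, we keep only this consequence, so that the class is closed under nonflat limits. All our results apply to $\kappa$-solutions in Perelman's sense, and our examples have bounded curvature.

Perelman proved that a $\kappa$-solution, blown down at points of bounded reduced distance, converges to a nonflat shrinking gradient Ricci soliton $\Sigma(M)$, called its \emph{asymptotic soliton}. Cheng and Zhang \cite{CZ}, on the way to their no shrinking breather theorem, found a general criterion for such a limit to exist. They also observed that its Gaussian density controls the noncollapsing constant of the whole solution. To make use of these results one has to know which solitons can appear. By Munteanu and Wang \cite{MW},
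\begin{equation}\label{form}
\Sigma(M)=(N\times\RR^k)/\Gamma,
\end{equation}
where $N$ is a simply connected compact symmetric space and $\Gamma$ is finite. Each of these spaces is its own asymptotic soliton. The question is which of them arise from solutions that are neither locally symmetric nor locally reducible.

In dimension three the answer is due to Perelman, who deduced that all $\kappa$-solutions other than the round space forms are noncollapsed with one universal constant \cite[1.5]{P2}. These solutions have since been classified \cite{Br2,BDS}, and so have the $\kappa$-solutions with uniformly positive isotropic curvature \cite{BN,BDNS} and the K\"ahler ones \cite{DZ,Li}. Further examples with positive curvature operator were constructed in \cite{La,Bu,Ha,CLL,LP}. Much recent work concerns flows modeled on the cylinders $\Sph^p\times\RR^k$; see \cite{BL,DDSZ,Fa}. Regarding the group $\Gamma$, Bamler \cite{B2} proved, in much greater generality, that it maps onto $\pi_1(M)$.

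Our main theorem holds in every dimension and assumes neither pinching nor symmetry.

\begin{thm}\label{main}
A simply connected $\kappa$-solution splits as a product of Ricci flows $M_0\times M_1$, either of which may be a point, with the following properties.
\begin{enumerate}[(1)]
\item $M_0$ is a product of homothetically shrinking irreducible compact symmetric spaces, none of which is a sphere.
\item $M_1$ is Euclidean, or its asymptotic soliton is a product
\[
\Sph^{p_1}\times\dots\times\Sph^{p_m}\times\RR^k,\qquad p_i\geq2.
\]
\end{enumerate}
In particular, $\pi_1(\Sigma(M))\cong\pi_1(M)$ for every $\kappa$-solution $M$.
\end{thm}

The low-dimensional picture may suggest that positive curvature operator forces $m=1$. This is not so.

\begin{thm}\label{examples}
Let $m\geq2$ and $p_1,\dots,p_m\geq2$. Put $N=\Sph^{p_1}\times\dots\times\Sph^{p_m}$ and $n=\dim N+m-1$.
\begin{enumerate}[(1)]
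\item There is a $\kappa$-solution on $\Sph^n$ with positive curvature operator and asymptotic soliton $N\times\RR^{m-1}$.
\item There is a $\kappa$-solution on $\RR^{n+1}$ with bounded positive curvature operator and asymptotic soliton $N\times\RR^{m}$.
\end{enumerate}
\end{thm}

The simplest example is an ancient solution on $\Sph^5$ which comes out of $\Sph^2\times\Sph^2\times\RR$. The solutions in (1) appear to be new. They are noncollapsed relatives of Fateev's solution on $\Sph^3$ (see \cite{F,BKN}) and of the mean curvature flows out of polytopes in \cite{BLT}. Steady solitons with the symmetries used in (2), for $m=2$, were constructed by a different method in \cite{LP}. Together with the round sphere, the two theorems give the following characterization.

\begin{cor}\label{iff}
A simply connected compact symmetric space $N$ appears in \eqref{form} for some $\kappa$-solution with positive curvature operator if and only if $N$ is a product of round spheres.
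\end{cor}

Theorem \ref{main} also shows that a $\kappa$-solution is locally symmetric whenever the space $N$ in \eqref{form} has no sphere factor. Its most useful consequence is that $\kappa$ is universal.

\begin{cor}\label{universal}
For every $n$ there is $\kappa_n>0$ such that every simply connected $n$-dimensional $\kappa$-solution, whatever the value of $\kappa$, is $\kappa_n$-noncollapsed on all scales.
\end{cor}

Let us describe the proof of Theorem \ref{main}. We join each space-time point to the asymptotic soliton by a path of bounded reduced distance, which we call its axis. We then try to carry a nontrivial loop, or a nonspherical factor, from the asymptotic soliton along this path. By induction on the dimension, this can fail only where the axis meets a region of definitely positive curvature. The axis of a point lying in the middle of a long almost minimizing segment meets no such region. In a suitably extremal noncompact counterexample, we can therefore move the soul of the asymptotic soliton out to the sphere at infinity without losing its topology, and this is impossible.

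The paper is arranged as follows. Section 2 recalls the facts we need about $\kappa$-solutions. In section 3, we study axes and set up the induction. Sections 4 and 5 treat the fundamental group and the nonspherical factors, and section 6 completes the proof of Theorem \ref{main}. In section 7, we prove Theorem \ref{examples}. Section 8 contains the proof of Corollary \ref{universal} and a remaining question.

\section{Preliminaries on $\kappa$-solutions}

Until the end of section 6, $C$ denotes constants depending only on $n$ and $\kappa$. Since $Ric\geq0$, distances do not increase with time.

\begin{thm}[{\cite[11.6, 11.7]{P1}}, see also Chapters 19 and 20 in \cite{C3}]\label{compact}
Let $(M_i^n,g_i(t),y_i)$ be pointed $\kappa$-solutions with $R(y_i,0)$ bounded. Then a subsequence converges smoothly to a $\kappa$-solution or to $\RR^n$. The same holds for closed Ricci flows on $[-T_i,0]$, $T_i\to\infty$, which have nonnegative curvature operator and are $\kappa$-noncollapsed on all scales.
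\end{thm}

Let $l(y,s)$ be the reduced distance from $(x,t)$ to $(y,s)$, and put $\tau=t-s$. The following estimates use only the curvature sign and the Harnack inequality.

\begin{thm}[{\cite[section 7]{P1}}, see also \cite{Y}]
On a $\kappa$-solution we have $\min l(\cdot,s)\leq n/2$ and
\begin{gather}
|\nabla l|^2+R\leq\frac{3l}{\tau},\qquad |\partial_s l|\leq\frac{2l}{\tau},\qquad d_t^2(x,y)\leq4\tau\, l(y,s),\label{l1}\\
d_s^2(y,y')\leq C\tau\big(1+l(y,s)+l(y',s)\big),\label{l2}\\
(\partial_\tau+\Delta)(4\tau l)\leq2n\quad\text{in the barrier sense.}\label{l3}
\end{gather}
\end{thm}

By \eqref{l1}, a $\kappa$-solution is locally uniformly Type I, in the sense of \cite{CZ}, along every sequence $(y_i,s_i)$ with $s_i\to-\infty$ and $l(y_i,s_i)$ bounded. Hence we have the following.

\begin{thm}[\cite{P1}; Theorem 6.1 and section 7 in \cite{CZ}]\label{asymptotic}
Along such a sequence, $(M,|s_i|^{-1}g(s_i),y_i)$ subconverges to a nonflat shrinking gradient Ricci soliton, and $l$ subconverges to its potential. The reduced volume based at $(x,t)$ is, on every scale, at least the Gaussian density of this soliton. A lower bound $V>0$ for all reduced volumes implies noncollapsing on all scales with a constant depending only on $n$ and $V$.
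\end{thm}

By \cite{MW}, the limit has the form \eqref{form}, and its potential lifts to $|\xi|^2/4+\mathrm{const}$, $\xi\in\RR^k$. Thus $\Gamma\subset\mathrm{Isom}(N)\times O(k)$. We call $Q=(N\times\{0\})/\Gamma$ the \emph{soul}. If $l(y_i,s_i)\leq C$, then the limit of $y_i$ lies within distance $C$ of $Q$.

Let $\mathfrak S$ be the set of $\kappa$-noncollapsed $n$-dimensional solitons of the form \eqref{form}, including $\RR^n$. This set is finite. Indeed, there are finitely many choices of $N$, noncollapsing bounds $|\Gamma|$, and a compact Lie group has finitely many conjugacy classes of subgroups of a given finite order.

\begin{lem}\label{deRham}
The de Rham splitting of a simply connected $\kappa$-solution at time $0$ is a splitting of the flow. Each nonflat irreducible factor is a $\kappa'$-solution for some $\kappa'>0$. It is either a compact symmetric space, or else it is diffeomorphic to a sphere or a Euclidean space and has positive sectional curvature at time $0$.
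\end{lem}

\begin{proof}
Hamilton's strong maximum principle \cite{H1} is local. It shows that the image of the curvature operator is the holonomy algebra, that its rank does not decrease in time, and that the de Rham splitting is independent of time on each interval of constant rank. At the finitely many times where the rank jumps, the earlier splitting refines the later one by continuity. This proves the first assertion.

The matrix Harnack inequality passes to factors. Reduced volume is multiplicative and at most $1$, so the factors are noncollapsed by Theorem \ref{asymptotic}.

By Berger's theorem, an irreducible factor which is not symmetric has full orthogonal holonomy, has full unitary holonomy, or is Einstein. In the last case it would be compact, and hence symmetric \cite{T}. In the first two cases the sectional curvature is positive. A noncompact factor is then diffeomorphic to a Euclidean space \cite{CG}. A compact factor with orthogonal holonomy is diffeomorphic to a sphere \cite{BW}. Finally, a compact K\"ahler $\kappa$-solution is locally symmetric \cite{Li}.
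\end{proof}

We shall also use the fact that a simply connected compact symmetric space with the integral homology of a sphere is a round sphere \cite{W}.

\section{Axes and the Asymptotic Soliton}

\begin{defn}
Given $(x,t)$, choose a minimum point of $l(\cdot,t-2^j)$ for each $j\in\mathbb Z$. Join consecutive points by minimizing geodesics of the earlier metric, traversed at constant speed. The resulting path $z(s)$, $s\leq t$, with $z(t)=x$, is called an \emph{axis} of $(x,t)$.
\end{defn}

By \eqref{l1} and \eqref{l2}, along an axis we have
\begin{equation}\label{axis}
l\leq C,\qquad R\leq C/\tau,\qquad |z'|\leq C/\sqrt\tau,\qquad d_t(x,z(s))\leq C\sqrt\tau.
\end{equation}
We fix one axis for each space-time point, although the next three lemmas hold for any choice.

\begin{lem}\label{merge}
Let $z$ and $\hat z$ be axes of $(x,t)$ and $(\hat x,\hat t)$, and let $T=\max\{t,\hat t\}$. For $s\leq s_0\leq\min\{t,\hat t\}$ and $\eta\in(0,1]$, we have
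\[
d_s(z(s),\hat z(s))\leq(1+\eta)\,d_{s_0}(z(s_0),\hat z(s_0))+C\eta^{-1}\sqrt{T-s}.
\]
In particular, if $\hat t=t$, then
\begin{equation}\label{coarse}
\big|d_s(z(s),\hat z(s))-d_t(x,\hat x)\big|\leq\eta\, d_t(x,\hat x)+C\eta^{-1}\sqrt{t-s}.
\end{equation}
\end{lem}

\begin{proof}
Let $\hat l$ be the reduced distance from $(\hat x,\hat t)$. For $\lambda\geq1$ define
\[
q(s)=\min_{y,\hat y}\Big(4\lambda(t-s)l(y,s)+4\lambda(\hat t-s)\hat l(\hat y,s)+d_s^2(y,\hat y)\Big).
\]
The minimum is attained, by \eqref{l2}. Bamler \cite[Theorem 3.5]{B1} showed that $(-\partial_s+\Delta_y+\Delta_{\hat y})d_s^2\leq C$ in the barrier sense. His proof is a computation along one minimizing geodesic, so it applies to any complete flow. Together with \eqref{l3} and \eqref{axis}, the maximum principle gives
\[
q(s)\leq d_{s_0}^2(z(s_0),\hat z(s_0))+C\lambda(T-s).
\]
At a minimum point, $d_s(y,\hat y)\leq\sqrt q$. By \eqref{l2}, both $d_s^2(y,z(s))$ and $d_s^2(\hat y,\hat z(s))$ are at most $C(T-s+q/\lambda)$. Taking $\lambda=C\eta^{-2}$ proves the first inequality. The lower bound in \eqref{coarse} follows from $d_s\geq d_t$ and \eqref{axis}.
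\end{proof}

\begin{lem}\label{Sigma}
Let $M$ be a $\kappa$-solution with universal cover $\widetilde M$.
\begin{enumerate}[(1)]
\item All blow-down limits along all axes of $M$ are isometric to one soliton $\Sigma(M)\in\mathfrak S$. The asymptotic soliton of a product is the product of the asymptotic solitons, where $\Sigma(\RR^k)=\RR^k$.
\item The group $\pi_1(M)$ is finite, and $\Sigma(\widetilde M)$ is a normal cover of $\Sigma(M)$ with this deck group. If $z$ is an axis and $s$ is sufficiently negative, then any two lifts of $z(s)$ are at distance at most $C\sqrt{|s|}$ at time $s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set of pointed limits along one axis is connected, and $\mathfrak S$ is finite. By Lemma \ref{merge}, any two axes are eventually within $C\sqrt{|s|}$ of each other. The reduced distance is additive on products.

(2) Let $\tilde z$ be an axis of a lift of the base point. Its projection has $l\leq C$, and so stays within $C\sqrt\tau$ of $z$. The deck translates of $\tilde z$ are axes, so any finite collection of them is eventually within $C\sqrt{|s|}$ of $\tilde z$. They are also $C^{-1}\sqrt{|s|}$-separated, because $M$ has bounded geometry at this scale along $z$. Hence the deck group is finite. In the limit it acts freely on $\Sigma(\widetilde M)$ with quotient $\Sigma(M)$.
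\end{proof}

We shall often take limits in the following way. Let $z_i$ be axes of points $(x_i,t_i)$ in $\kappa$-solutions $M_i$, and let $\tau_i>0$. Translate and rescale so that $t_i=0$ and $\tau_i=1$. By \eqref{axis} and Theorem \ref{compact}, a subsequence converges on $(-\infty,-\frac14]$ to a flow $Y$, which is a $\kappa$-solution or $\RR^n$, and $z_i$ converges to a path $z$. We call $(Y,z)$ a \emph{limit at the scales $\tau_i$}.

\begin{lem}\label{limitaxis}
For $s\leq-2$, the path $z$ stays within $C\sqrt{|s|}$ of an axis of $Y$. Thus Lemma \ref{Sigma} applies to $z$.
\end{lem}

\begin{proof}
By Lemma \ref{merge}, $z_i$ stays within $C\sqrt{|s|}$ of an axis of $(z_i(-1),-1)$. By the last inequality in \eqref{l1}, the minimizing $\mathcal L$-geodesics ending on the latter axis at a fixed time remain in a bounded set. So the limit of these axes has reduced distance at most $C$ from $(z(-1),-1)$ in $Y$. Now apply \eqref{l2}.
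\end{proof}

By Lemmas \ref{deRham} and \ref{Sigma}, Theorem \ref{main} reduces to the following statement.

\begin{prop}\label{key}
If a $\kappa$-solution is diffeomorphic to $\RR^n$ or $\Sph^n$, then its asymptotic soliton is a product of round spheres and a Euclidean space.
\end{prop}

If $\Sigma(M)$ is compact, then it is diffeomorphic to $M$, and so it is a round sphere. This settles the case $n=2$. From now until the end of section 6, we fix $n\geq3$ and $\kappa$, and we assume Proposition \ref{key} in all lower dimensions.

\begin{lem}\label{reducible}
Let $Y$ be $\RR^n$, or an $n$-dimensional $\kappa$-solution which has a plane of zero curvature at its final time. Then the natural map $\pi_1(\Sigma(Y))\to\pi_1(Y)$ is an isomorphism. Suppose moreover that $\Sigma(Y)=E\times\Sigma'$, where $E$ is a simply connected irreducible compact symmetric space other than a sphere. Then this splitting is the blow-down of a splitting $Y=E\times Y'$.
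\end{lem}

\begin{proof}
By Lemma \ref{deRham}, $\widetilde Y$ is flat, symmetric, or reducible. By the induction hypothesis, it therefore satisfies the conclusion of Theorem \ref{main}. So $\Sigma(\widetilde Y)$ is simply connected, and the first assertion follows from Lemma \ref{Sigma}(2). Furthermore, $E$ is the blow-down of a factor of $\widetilde Y$. The deck group preserves this factor and acts trivially on it, since it does so in the blow-down.
\end{proof}

A \emph{counterexample} will mean a $\kappa$-solution $M$, diffeomorphic to $\RR^n$ or $\Sph^n$, whose asymptotic soliton is noncompact and satisfies one of the following conditions.
\begin{enumerate}[(I)]
\item $\Sigma(M)$ is not simply connected.
\item $\Sigma(M)=E\times\Sigma'$, with $E$ as in Lemma \ref{reducible}.
\end{enumerate}
We must show that neither kind exists. In a counterexample, we let $z_0$ be the axis of some point at time $0$. For very negative $s$, we let $Q_s\subset M$ be the copy of the soul of $\Sigma(M)$ near $z_0(s)$ provided by the convergence. The next two sections prove the following.

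\begin{prop}\label{good}
For each of the two kinds there is $\delta=\delta(n,\kappa)>0$ such that the space-time points of every counterexample of that kind can be divided into \emph{good} and \emph{bad} points with the following properties.
\begin{enumerate}[(1)]
\item To each bad point $(x,t)$, with axis $z$, there is associated a number $\tau>0$ such that all sectional curvatures at $(z(t-\tau),t-\tau)$ are at least $\delta/\tau$. For a sequence of bad points, every noncompact limit at the scales $4\tau_i$ is a counterexample of the same kind.
\item Let $s$ be sufficiently negative, and let $\mathcal G_s\subset M$ be the set of good points at time $s$. Then the inclusion of $Q_s$ cannot be deformed inside $\mathcal G_s$ to a composition $Q_s\to\Sph^{n-1}\to\mathcal G_s$.
\end{enumerate}
\end{prop}

\section{Persistence of the Fundamental Group}

In this section, we prove Proposition \ref{good} for counterexamples of kind (I). For an axis $z$ of $(x,t)$, define the \emph{funnel}
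\[
F_A(z,\sigma)=\big\{(y,s)\ \big|\ t-s>\sigma,\ d_s(y,z(s))<A\sqrt{t-s}\big\}.
\]

Consider a soliton in $\mathfrak S$ with a base point within distance $C$ of the soul. Outside a fixed disc bundle over the soul, the radial vector field of $\RR^k$ makes an acute angle with every minimizing geodesic arriving from the base point. On bounded sets, this property is stable under smooth approximation. Hence there is $A_0(n,\kappa)$ with the following property. If $A\geq A_0$ and the rescaled flow near $z$ is sufficiently close to the soliton during a short time interval, then the corresponding slab of $F_A$ deformation retracts onto a copy of the soul.

By van Kampen's theorem, $F_A(z,\sigma)$ has fundamental group $\Gamma=\pi_1(\Sigma(M))$ for all large $\sigma$. We call such a set the \emph{far end} of the funnel. Inclusions between far ends, for different axes and widths, induce isomorphisms of fundamental groups.

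Our first lemma slides paths into the far end. It is a quantitative form, in our setting, of the surjectivity proved in \cite{B2}.

\begin{lem}\label{slide}
There are constants $a$ and $A_1$, depending only on $n$ and $\kappa$, with the following property. Let $z$ and $\hat z$ be the axes of $(x,t)$ and $(\hat x,t)$, and let $\tau\geq d_t^2(x,\hat x)$ be positive. Then $z$ and $\hat z$ can be joined at time $t-\tau$ by a path $c$ of length at most $a\sqrt\tau$. For every such $c$, there are $\tau'\in[2\tau,A_1\tau]$ and a path $c'$ of length at most $a\sqrt{\tau'}$ joining them at time $t-\tau'$, such that the quadrilateral formed by $c$, $\hat z$, $c'$, and $z$ is null-homotopic in $F_{A_1}(z,\tau/2)$.
\end{lem}

\begin{proof}
The first assertion is \eqref{coarse}. Suppose that the second fails along a sequence with $A_1\to\infty$. Take a limit $(Y,z)$ at the scales $\tau_i$, together with limits $\hat z$ and $c$ of the other paths.

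Apply \eqref{coarse} and Lemmas \ref{Sigma}(2) and \ref{limitaxis}. If $a=a(n,\kappa)$ is large, they show that for large $\Lambda$ all lifts of $z(-\Lambda)$ and $\hat z(-\Lambda)$ to $\widetilde Y$ are within $a\sqrt\Lambda/2$ of each other. The path which follows $z$, then $c$, and then $\hat z$ is therefore homotopic, relative to its end points, to a path of length at most $a\sqrt\Lambda/2$ at time $-\Lambda$. The homotopy has compact image, so it can be transplanted to $M_i$. This is a contradiction.
\end{proof}

Fix $A=A(n,\kappa)$ much larger than $A_0$, $A_1$, and the constants in \eqref{axis} and \eqref{coarse}. We call $(x,t)$ \emph{good} if the homomorphism $\Gamma\to\pi_1(F_A(z,0))$ induced by the far end is injective.

\begin{proof}[Proof of Proposition \ref{good}(1) for kind (I)]
For a bad point, let $\tau_*$ be the supremum of those $\sigma$ for which $\Gamma\to\pi_1(F_A(z,\sigma))$ is not injective. It is finite, and it is positive because a null-homotopy has compact image. Set $\tau=\tau_*/4$.

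Take any sequence of bad points, possibly in different counterexamples, and a limit $Y$ at the scales $\tau_*$.

\smallskip
\noindent\underline{Claim}: $\pi_1(\Sigma(Y))\to\pi_1(Y)$ is not an isomorphism.
\smallskip

Suppose that it is. Fix a large $\Lambda$. Write the rescaled funnel $F_A(z_i,\frac12)$ as the union of $U=F_A(z_i,\Lambda)$ and the part $L$ where $\frac12<|s|<\Lambda+1$. For large $i$, the slab $U\cap L$ has fundamental group $\pi_1(\Sigma(Y))$. The projection of $L$ to $M_i$ lies in a region which the convergence identifies with a subset of $Y$. This gives a homomorphism $\pi_1(L)\to\pi_1(Y)$, and so $\pi_1(U\cap L)\to\pi_1(L)$ has a left inverse.

By van Kampen's theorem, $\pi_1(U)\to\pi_1(U\cup L)$ has a left inverse as well. Since $\Gamma$ injects into $\pi_1(U)$, it injects into $\pi_1(F_A(z_i,\frac12))$. This contradicts $\tau_*=1$ and proves the claim.

By Lemma \ref{reducible}, every such $Y$ has positive sectional curvature at time $-\frac14$. The existence of $\delta$ follows by compactness. If $Y$ is noncompact, then it is diffeomorphic to $\RR^n$, and the claim says that it is a counterexample of kind (I).
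\end{proof}

\begin{proof}[Proof of Proposition \ref{good}(2) for kind (I)]
The sphere $\Sph^{n-1}$ is simply connected and $Q_s$ is not. So it suffices to show that a loop $c$ in $Q_s$ which bounds a continuous disc in $\mathcal G_s$ is contractible in $Q_s$. Write $z_x$ for the axis of $(x,s)$.

For each $x$ in the image of the disc, choose $\sigma_x>0$ so small that the flow is almost Euclidean on $B_s(x,2A\sqrt{\sigma_x})\times[s-\sigma_x,s]$. The slice $B_x$ of $F_A(z_x,0)$ at time $s-\sigma_x$ is then contractible. Put
\[
\widehat F_x=F_A(z_x,\sigma_x)\cup\big(B_x\times[s-\sigma_x,s]\big).
\]
Since $x$ is good, $\Gamma$ injects into $\pi_1(\widehat F_x)$. By \eqref{coarse} and the choice of $A$, we have $F_{A/2}(z_v,0)\subset\widehat F_x$ for all $v\in O_x=B_s(x,\sqrt{\sigma_x})$.

Cover the image of the disc by finitely many $O_x$, and take $\sigma$ much smaller than the corresponding $\sigma_x$. Triangulate the disc so that the image of each triangle has diameter less than $\sqrt\sigma$ and lies in one of these sets. For each edge $vv'$, join $z_v$ to $z_{v'}$ at time $s-\sigma$ by a minimizing geodesic. The three geodesics of a triangle lying in $O_x$ form a loop in $B_x$, which is contractible.

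Apply Lemma \ref{slide} repeatedly to each of these geodesics. This deforms the $1$-skeleton arbitrarily far into the past, with each vertex moving along its axis. The boundary of a triangle lying in $O_x$ stays in $\widehat F_x$ throughout. It ends as a loop in the far end of $\widehat F_x$, and by injectivity it is contractible there. Consequently, the deformed boundary of the whole disc is contractible in the far end of $F_{A'}(z_0,0)$, where $A'=A+C$.

The boundary vertices lie within $C\sqrt{|s|}$ of $z_0(s)$. By Lemma \ref{merge}, the entire deformation of $c$ therefore takes place in $F_{A'}(z_0,|s|/2)$. If $s$ is sufficiently negative, then the inclusion of $Q_s$ in this set induces an isomorphism of fundamental groups. Thus $c$ is contractible in $Q_s$.
\end{proof}

\section{Persistence of a Nonspherical Factor}

We now turn to kind (II). There are finitely many possibilities for $E$, so we fix one, normalized by $Ric=\frac12g_E$. Let $G=\mathrm{Isom}(E)$. We first choose $D$ large, so that $C/\sqrt D$ is much smaller than the convexity radius of $E$, and then choose $\varepsilon$ small. The symbol $\Psi$ denotes quantities which tend to $0$ with $\varepsilon$ when $n$, $\kappa$, and $D$ are fixed.

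\begin{defn}
Let $z$ be an axis of $(x,t)$, and let $s=t-\tau$. A \emph{projection at scale $\tau$} along $z$ is a smooth map $\pi:B_s(z(s),\varepsilon^{-1}\sqrt\tau)\to E$, together with a number $r>0$, such that
\[
|\nabla d\pi|\leq\frac{\varepsilon}{\tau},\qquad |r^2d\pi\circ d\pi^*-\mathrm{id}|\leq\varepsilon,\qquad \varrho:=\frac{r^2}{\tau}\in\Big[\frac14,2D\Big].
\]
\end{defn}

Call two projections $(\pi,r)$ and $(\pi',r')$, possibly along different axes, \emph{neighbors} if the following three conditions hold:
\begin{itemize}
\item their scales have ratio in $[D^{-2},D^2]$;
\item their times $s$ and $s'$ differ by at most $D^2\tau$;
\item their base points are within $D^2\sqrt\tau$ of each other at the earlier time.
\end{itemize}

\begin{lem}\label{dichotomy}
For two neighbors, one of the following holds on the ball of radius $D^5\sqrt\tau$ about either base point.
\begin{enumerate}[(a)]
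\item There is $\gamma\in G$ with $d_E(\pi',\gamma\pi)\leq\Psi$, the horizontal distributions are $\Psi$-close, and $|(r'^2+s')-(r^2+s)|\leq\Psi\tau$.
\item The horizontal distributions are orthogonal up to an error $\Psi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varepsilon\to0$ and pass to a limit by Theorem \ref{compact}. Each projection converges in $C^1$ to a submersion with parallel differential which is a homothety on horizontal vectors. Since $E$ is simply connected, this is the projection of a product splitting. By Lemma \ref{deRham}, the splitting at the later time persists to the earlier time, and $r^2+s$ is constant along it. Two nonflat irreducible factors either coincide or are orthogonal.
\end{proof}

In case (a), we call the projections \emph{compatible}. By the lemma, compatibility is transitive among mutual neighbors. A \emph{marking} of an axis on $[\sigma,\infty)$ is a choice of a projection at each scale $\tau\geq\sigma$, such that any two whose scales have ratio at most $2$ are compatible. Summing (a) over dyadic scales, we find that along a marking
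\begin{equation}\label{ratio}
\big|\varrho(\theta\tau)-1-\theta^{-1}(\varrho(\tau)-1)\big|\leq\Psi\qquad\text{for all }\theta\geq1.
\end{equation}

Let $M$ be a counterexample with $\Sigma(M)=E\times\Sigma'$. Choosing successively compatible projections, we obtain a marking of $z_0$ at all large scales. We may take $r^2=|s|$, with errors tending to $0$ on larger and larger balls. We call it the \emph{reference marking}.

A marking of another axis is \emph{admissible} if it is compatible with the reference marking at all large scales. By Lemma \ref{merge}, every axis has an admissible marking on some interval $[\sigma,\infty)$. We call $(x,t)$ \emph{good} if its axis has an admissible marking on an interval $[\sigma,\infty)$ with $\varrho(\sigma)\geq D$.

\begin{proof}[Proof of Proposition \ref{good}(1) for kind (II)]
For a bad point, let $\tau_*$ be the infimum of those $\sigma$ for which there is an admissible marking on $[\sigma,\infty)$. It is positive, because the flow is almost Euclidean near $(x,t)$ on small scales. Set $\tau=\tau_*/4$.

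Consider a sequence of bad points and a limit $Y$ at the scales $\tau_*$. After rescaling, we have admissible markings on $[1.01,\infty)$, and they satisfy $\varrho<D$.

Fix a large $\Lambda$. For large $i$, the flow $M_i$ at scale $\Lambda$ is as close to $\Sigma(Y)$ as we please. So $\Sigma(Y)$ carries a projection with $2\varepsilon$ in place of $\varepsilon$. Since $\mathfrak S$ is finite, the limit argument of Lemma \ref{dichotomy} shows, for small $\varepsilon$, that this projection is close to an exact one. Thus $\Sigma(Y)=E\times\Sigma''$.

Suppose that $Y$ has a plane of zero curvature at time $-\frac14$. By Lemma \ref{reducible}, the exact projection comes from a splitting $Y=E\times Y'$. In this splitting $r^2=|s|+c$ for some $c>-\frac14$. Transplant the projection $Y\to E$ to $M_i$. Its errors tend to $0$ on all scales in $[0.9,\Lambda]$, and it is compatible with the marking at scale $\Lambda$.

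Now descend in steps of ratio at most $\frac32$. Compatibility at one scale gives $\varrho\leq D+\Psi$ for the transplanted map. Hence it has $\frac14\leq\varrho\leq2D$ at the next scale, and it is a projection there. By transitivity it remains compatible with the marking, wherever the latter is defined. In this way we extend the marking to $[0.9,\infty)$, contradicting $\tau_*=1$.

So every such $Y$ has positive sectional curvature at time $-\frac14$, and $\delta$ exists by compactness. If $Y$ is noncompact, then it is diffeomorphic to $\RR^n$ and is a counterexample of kind (II).
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}(2) for kind (II)]
The soul $Q_s$ contains a copy of $E$ on which the reference projection is close to an isometry. Suppose that the deformation in question exists. Restricting it to $E$ and passing to a mapping cylinder, we obtain a finite complex $K\supset E$, homotopy equivalent to $\Sph^{n-1}$, and a map $x:K\to\mathcal G_s$ extending the inclusion of $E$.

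We shall construct a continuous map $\Phi:K\to E$ whose restriction to $E$ is homotopic to an isometry. The homology of $E$ is then a direct summand of that of $\Sph^{n-1}$. So $E$ is a round sphere, which is a contradiction.

\smallskip
\noindent\underline{Step 1}: \emph{The range of scales.} For $w\in K$, choose an admissible marking of the axis $z_w$ of $(x(w),s)$ on $[\sigma(w),\infty)$, with $\varrho(\sigma(w))\in[D,2D]$. For $w\in E$, we use the reference projections themselves, with $r^2=|s|+\tau$ and $\sigma(w)=|s|/(D-1)$. By Lemma \ref{merge}, this is allowed when $s$ is sufficiently negative.

Let $w'$ be close to $w$. By \eqref{coarse}, the two markings consist of neighbors at all common scales. They are compatible at large scales, and hence at all common scales. By \eqref{ratio}, it follows that $\sigma(w')/\sigma(w)\in[\frac13,3]$.

A partition of unity now gives a continuous function $\tau_1$ on $K$, constant on $E$, with $\sigma\leq\tau_1\leq9\sigma$. Note that $\varrho(\tau_1)\geq D/10$. Since $K$ is compact, there is a constant $\tau_2>\max\tau_1$ at which all these markings are compatible with the reference marking. Put
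\[
W=\{(w,\tau)\mid\tau_1(w)\leq\tau\leq\tau_2\},\qquad W_0=\{(w,\tau)\in W\mid w\in E\text{ or }\tau=\tau_2\}.
\]
Then $W$ deformation retracts onto $W_0$.

\smallskip
\noindent\underline{Step 2}: \emph{A principal bundle.} Cover $W$ by finitely many open sets $O_\alpha$, each carrying one projection $\pi_\alpha$ which is compatible with the markings at all points of $O_\alpha$. Let $\chi_\alpha$ be a subordinate partition of unity. We arrange that the sets meeting $W_0$ carry reference projections, and that on $W_0$ the functions $\chi_\alpha$ depend on $\tau$ alone.

On overlaps, $\pi_\alpha$ is $\Psi$-close to $\gamma_{\alpha\beta}\pi_\beta$ for constants $\gamma_{\alpha\beta}=\gamma_{\beta\alpha}^{-1}\in G$. The projections are onto, so these constants satisfy the cocycle condition up to an error $\Psi$.

We correct this error by the averaging method of \cite{GKR}. Give $G$ a bi-invariant metric, and replace $\gamma_{\alpha\beta}$ by the center of mass of the elements $\gamma_{\alpha\lambda}\gamma_{\lambda\beta}$ with weights $\chi_\lambda$. At any given point we may write $\gamma_{\alpha\beta}=k_\alpha\exp(a_{\alpha\beta})k_\beta^{-1}$, where $a_{\alpha\beta}=-a_{\beta\alpha}$ has the size of the error. The replacement changes $a_{\alpha\beta}$ into
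\[
c_\alpha-c_\beta+O(|a|^2),\qquad c_\alpha=\sum_\lambda\chi_\lambda a_{\alpha\lambda}.
\]
So the error is squared, up to a constant. Iteration converges uniformly to a continuous cocycle $\hat\gamma_{\alpha\beta}$ which is $\Psi$-close to $\gamma_{\alpha\beta}$.

Over $W_0$, the principal $G$-bundle defined by $\hat\gamma$ is pulled back from an interval. So it has a section there which depends on $\tau$ alone, and this section extends over $W$. In other words, after shrinking the $O_\alpha$ to the sets $\{\chi_\alpha>0\}$, there are continuous maps $\phi_\alpha:O_\alpha\to G$ such that $\phi_\alpha\pi_\alpha$ and $\phi_\beta\pi_\beta$ are $\Psi$-close on overlaps. On $W_0$, they depend on $\tau$ alone.

\smallskip
\noindent\underline{Step 3}: \emph{Evaluation at the smallest scale.} Take a fine partition of unity $\{\chi'_j\}$ on $K$ and points $w_j\in\operatorname{spt}\chi_j'$. Let $y_j=z_{w_j}(s-\tau_1(w_j))$. For $w\in K$, consider the points
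\[
\phi_\alpha(w,\tau_1(w))\,\pi_\alpha(y_j)\in E,\qquad\text{with weights}\quad\chi_\alpha(w,\tau_1(w))\,\chi_j'(w).
\]
The points $y_j$ with nonzero weight are within $C\sqrt{\tau_1}$ of each other, and $|d\pi_\alpha|\leq C/\sqrt{D\tau_1}$. So the displayed points with nonzero weight lie in a ball of radius $C/\sqrt D+\Psi$. Let $\Phi(w)$ be their center of mass. Then $\Phi$ is continuous.

If $w\in E$, then the relevant $y_j$ are within $C\sqrt{\tau_1}$ of $x(w)$ by \eqref{axis}, and $\phi_\alpha$ does not depend on $w$. Hence $\Phi|_E$ is within $C/\sqrt D+\Psi$ of an isometry, and so is homotopic to it.
\end{proof}

\section{Proof of the Main Theorem}

We fix one of the two kinds of counterexamples, and first give a metric criterion for a point to be good.

\begin{lem}\label{strained}
There is $\eta=\eta(n,\kappa)\in(0,\frac1{10})$ with the following property. Let $M$ be a counterexample, and let $s$ be sufficiently negative. Suppose that $x,x_+,x_-\in M$ and $\rho>0$ satisfy
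\[
d_s(x,x_\pm)=\rho,\qquad d_s(x_+,x_-)\geq(2-\eta)\rho,\qquad d_s(x,z_0(s))\leq3\rho.
\]
Then $(x,s)$ is good.
\end{lem}

\begin{proof}
Suppose that $(x,s)$ is bad, and let $\tau$ be as in Proposition \ref{good}(1). Let $z$ and $z_\pm$ be the axes of $(x,s)$ and $(x_\pm,s)$.

Assume first that $\sqrt\tau\leq\eta\rho$. Apply \eqref{coarse} with parameter $\sqrt\eta$. At time $s-\tau$, the three axes form a triangle whose sides are $\rho$, $\rho$, and $2\rho$, up to errors $C\sqrt\eta\,\rho$. If this happened for a sequence $\eta\to0$, then by Toponogov's theorem a limit of $(M,\tau^{-1}g(s-\tau),z(s-\tau))$ would contain a line. It would then split, although all its sectional curvatures at the base point are at least $\delta$. So this case does not occur once $\eta$ is small.

Hence $\sqrt\tau>\eta\rho$. By Lemma \ref{merge}, at time $s-\tau$ the axis $z$ is within $C\eta^{-1}\sqrt{|s-\tau|}$ of $z_0$. For very negative $s$, the rescaled metric in this region is as close as we please to $\Sigma(M)$. The latter is noncompact, so it has a plane of zero curvature at every point. This contradicts the lower bound $\delta/\tau\geq\delta/|s-\tau|$.
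\end{proof}

\begin{proof}[Proof of Proposition \ref{key} and Theorem \ref{main}]
Suppose that a counterexample $M$ exists.

\smallskip
\noindent\underline{Step 1}: \emph{A noncompact counterexample.} Since $\dim Q_s<n$, the inclusion $Q_s\to M$ is null-homotopic. By Proposition \ref{good}(2), there are therefore bad points $(x_i,t_i)$ with $t_i\to-\infty$. Let $\tau_i$ be the associated numbers. Put $s_i=t_i-\tau_i$, and let $y_i$ be the position of the axis of $(x_i,t_i)$ at time $s_i$.

The sectional curvatures at $(y_i,s_i)$ are at least $\delta/|s_i|$. As at the end of the previous proof, this forces
\begin{equation}\label{far}
d_{s_i}(y_i,z_0(s_i))\big/\sqrt{|s_i|}\to\infty.
\end{equation}
Since $\tau_i\leq|s_i|$, a limit $Y$ at the scales $4\tau_i$ is noncompact. It is thus a counterexample of the same kind.

\smallskip
\noindent\underline{Step 2}: \emph{An extremal counterexample.} Define $\alpha\in(0,\frac\pi2)$ by $\cos\alpha=1-\eta/4$. For a noncompact $\kappa$-solution, let $\mathfrak r(t)$ be the largest number of rays from the vertex of the asymptotic cone of $g(t)$ whose mutual angles are at least $\alpha$. This number is bounded in terms of $n$ and $\alpha$.

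By \eqref{coarse}, the asymptotic cone at any time embeds isometrically, with its vertex, in the asymptotic cone at each earlier time. So $\mathfrak r(t)$ equals its maximum $\mathfrak r(M)$ for all sufficiently negative $t$.

We now take $M$ to be a noncompact counterexample of the given kind for which $\mathfrak r=\mathfrak r(M)$ is largest, and apply Step 1 to it. At time $s_i$, choose $\mathfrak r$ rays from $y_i$ whose mutual angles at infinity are at least $\alpha$. For such a ray $\xi$, let
\[
b(x)=\lim_{r\to\infty}\big(r-d_{s_i}(x,\xi(r))\big)
\]
be its Busemann function. It is convex and $1$-Lipschitz, and $b(y_i)=0$. We claim that for all large $i$ one of these rays satisfies
\begin{equation}\label{aligned}
b(z_0(s_i))>(1-\eta/4)\,d_{s_i}(y_i,z_0(s_i)).
\end{equation}
Otherwise, along a subsequence, the segment from $y_i$ to $z_0(s_i)$ makes a comparison angle at least $\alpha$ with each of the rays. By \eqref{far}, it converges to a further ray in $Y$. The monotonicity of comparison angles then gives $\mathfrak r(Y)\geq\mathfrak r+1$, contrary to the choice of $M$.

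\smallskip
\noindent\underline{Step 3}: \emph{Moving the soul to infinity.} Fix a large $i$, and write $s=s_i$, $y=y_i$, $d=d_s(y,\cdot)$, and $\theta=b/d$. By \eqref{far} and \eqref{aligned}, on $Q_s$ we have $\theta\geq1-\eta/2$ and $b\geq\frac12d(z_0(s))$.

Every point $x$ satisfying
\begin{equation}\label{cone}
\theta(x)\geq1-\eta,\qquad b(x)\geq\tfrac12d(z_0(s))
\end{equation}
is good. To see this, take $\rho=d(x)$ and $x_-=y$. Let $x_+$ be the point at distance $\rho$ from $x$ on a ray along which $b$ grows at unit rate. Then $d_s(x_+,x_-)\geq b(x_+)\geq(2-\eta)\rho$. Also $d_s(x,z_0(s))\leq\rho+2b(x)\leq3\rho$. So Lemma \ref{strained} applies.

Let $x\neq y$, and let $u$ be the initial direction of a segment from $x$ to $y$. By convexity, every subgradient $\zeta$ of $b$ at $x$ satisfies $\langle\zeta,-u\rangle\geq\theta(x)$. The subdifferential is upper semicontinuous. Hence, for any $\varepsilon>0$, a partition of unity gives a smooth vector field $X$ on $M\setminus\{y\}$ with $|X|\leq1$ and $\langle\zeta,X\rangle\geq\theta-\varepsilon$ for all subgradients $\zeta$. Along its flow lines, as long as $\theta>0$, we have almost everywhere
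\[
b'\geq\theta-\varepsilon,\qquad \theta'=\frac{b'-\theta d'}{d}\geq-\frac{\varepsilon}{d}.
\]
Given any flow time, we can therefore choose $\varepsilon$ so small that the flow lines from $Q_s$ satisfy \eqref{cone} and $b'\geq\frac12$ up to that time. So $Q_s$ can be deformed inside $\mathcal G_s$ out of any compact set.

Finally, the blow-down of $(M,g(s))$ is a metric cone. Hence every $x$ outside some compact set satisfies the hypothesis of Lemma \ref{strained} with $x_-=z_0(s)$. Since $M$ is diffeomorphic to $\RR^n$, the set $\mathcal G_s$ contains the complement of a large coordinate ball. This complement deformation retracts onto a copy of $\Sph^{n-1}$. We have thus deformed $Q_s$ in the way forbidden by Proposition \ref{good}(2). This contradiction completes the induction.
\end{proof}

\section{Construction of the Ancient Solutions}

In this section, we prove Theorem \ref{examples}. We start the Ricci flow from large convex hypersurfaces in a product of Bryant solitons, and take a limit near the extinction time. The difficulty is to prevent the limit from splitting. We do this by showing that the angles between the gradients of the warping functions are almost preserved wherever the curvature is small.

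Constants now depend only on $p_1,\dots,p_m$, and $\Box=\partial_t-\Delta$.

Let $(B_i,f_i)$ be the Bryant soliton of dimension $p_i+1$, normalized by $Ric_i=\nabla^2f_i$ and $R_i+|\nabla f_i|^2=1$. Its metric is $dr^2+\psi_i^2g_{\Sph^{p_i}}$, where $\psi_i$ increases from $0$ to $\infty$. Write $|\nabla\psi_i|^2=\beta_i(\psi_i)$ and $u_i=\psi_i^2/(2(p_i-1))$. We use the following standard facts; see Chapter 1 in \cite{C1}.
\begin{itemize}
\item The curvature operator is positive. The radial sectional curvature is bounded by a multiple of the tangential one, which is $(1-\beta_i)/\psi_i^2$.
\item Each of $R_i$, $\beta_i$, and $(1-\beta_i)/\psi_i^2$ is comparable to $(1+\psi_i^2)^{-1}$.
\item The soliton has bounded geometry at the scale $R_i^{-1/2}$, and $|\nabla u_i-\nabla f_i|\to0$ at infinity.
\end{itemize}

On $B_1\times\dots\times B_m$, put $F=\sum f_i$, and mark curvatures with a hat. For large $L$, let $M_L=\{F=L\}$ with the induced metric. This is a sphere of dimension $n$. The group $G=\prod O(p_i+1)$ acts on it isometrically and without fixed points.

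\begin{lem}\label{initial}
The metric on $M_L$ has positive curvature operator and satisfies
\begin{equation}\label{init}
-C\,Ric\leq\nabla^2f_i\leq C\,Ric,\qquad\big|\langle\nabla f_i,\nabla f_j\rangle-\delta_{ij}+\tfrac1m\big|\leq CR.
\end{equation}
The Ricci flow starting from it is $\kappa$-noncollapsed on all scales, with $\kappa$ independent of $L$.
\end{lem}

\begin{proof}
On $M_L$ we have $\frac12\leq|\hat\nabla F|^2\leq m$, because at least one $f_i$ is large. The second fundamental form is the restriction of $\widehat{Ric}/|\hat\nabla F|$, which is positive definite. By the Gauss equation, the curvature operator is positive.

The unit normal $\mathbf n$ is radial in each factor. By the first fact above, $\widehat{Rm}(X,\mathbf n,\mathbf n,X)\leq(1-c)\widehat{Ric}(X,X)$. The Gauss equation then shows that $Ric$ is comparable to the restriction of $\widehat{Ric}$, and that $R$ is comparable to $\hat R$. Now \eqref{init} follows from the formulas
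\begin{align*}
\nabla^2f_i&=Ric_i-\frac{1-R_i}{m-\hat R}\,\widehat{Ric},\\
\langle\nabla f_i,\nabla f_j\rangle&=(1-R_i)\delta_{ij}-\frac{(1-R_i)(1-R_j)}{m-\hat R}.
\end{align*}

The second fundamental form is bounded by $C\hat R\leq C\hat R^{1/2}$. So the balls of radius $cR^{-1/2}$ in $M_L$ have uniformly bounded geometry at their own scale, and $R$ varies by a bounded factor on each of them. Summing the local Sobolev inequalities over a cover of bounded multiplicity gives
\[
\|\varphi\|_{2n/(n-2)}^2\leq C\int\big(4|\nabla\varphi|^2+R\varphi^2\big).
\]
By Jensen's inequality, Perelman's $\nu$-entropy is bounded below independently of $L$. The last assertion follows from \cite[section 4]{P1}.
\end{proof}

By \cite{BW}, the flow shrinks to a round point. It is $G$-invariant, so on the union of the principal orbits it is a warped product $g_B+\sum\psi_i^2g_{\Sph^{p_i}}$ over a base of dimension $m-1$. We keep the notation $\psi_i$ and $u_i$ for the evolving functions. They satisfy
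\begin{equation}\label{warp}
\Box\psi_i=-\frac{p_i-1+|\nabla\psi_i|^2}{\psi_i},\qquad\Box u_i=-1-\frac{2|\nabla\psi_i|^2}{p_i-1}.
\end{equation}
The function $u_i$ is smooth on all of $M_L$. Let $h_i$ be the solution of $\Box h_i=0$ with initial value $f_i$.

\begin{prop}\label{estimates}
The following estimates hold along the flow, uniformly in $L$.
\begin{enumerate}[(1)]
\item $|\nabla^2h_i|\leq CR$ and $\big|\langle\nabla h_i,\nabla h_j\rangle-\delta_{ij}+\frac1m\big|\leq CR$.
\item $|\nabla\psi_i|^2\leq\beta_i(\psi_i)\leq C(1+\psi_i^2)^{-1}\leq CR$.
\item $|\nabla u_i-\nabla h_i|\leq\varepsilon+C_\varepsilon R+CR^{1/4}$ for every $\varepsilon>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Both $\nabla^2h_i$ and $Ric$ solve the Lichnerowicz heat equation. This equation preserves nonnegativity when the sectional curvature is nonnegative; comparison with $Ric$ is used in the same way in \cite{Br1}. So the first estimate in \eqref{init} persists.

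Let $h$ be one of the functions $h_i\pm h_j$. Then $\Box|\nabla h|^2=-2|\nabla^2h|^2$ is bounded in absolute value by a multiple of $\Box R=2|Ric|^2$. By the maximum principle and polarization, the second estimate persists as well.

(2) We use the Bryant soliton as a barrier, as is done for rotationally symmetric flows in \cite{AIK}. Drop the index $i$, and put $w=|\nabla\psi|^2$. We have $|\nabla^2\psi|^2\geq pw^2/\psi^2+|\nabla w|^2/(4w)$. Hence, where $\psi$ and $w$ are positive, \eqref{warp} gives
\[
\Box w\leq-\frac{|\nabla w|^2}{2w}-\frac2\psi\langle\nabla\psi,\nabla w\rangle+\frac{2(p-1)w(1-w)}{\psi^2}.
\]
Equality holds on the Bryant soliton, which means that
\[
\beta\beta''-\frac12\beta'^2+\frac{p-1-\beta}{\psi}\beta'+\frac{2(p-1)\beta(1-\beta)}{\psi^2}=0.
\]
The function $v=w-\beta(\psi)$ is initially nonpositive, and it vanishes where $\psi=0$. At a positive spatial maximum of $v$, the two formulas give
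\[
\partial_tv\leq\Big(\beta''-\frac{\beta'}{\psi}+\frac{2(p-1)(1-w-\beta)}{\psi^2}\Big)v.
\]
The coefficient is bounded above, because $\beta$ is smooth and even, and $w>\beta>\frac12$ when $\psi$ is small. So $v\leq0$. It follows that $R\geq(1-w)/\psi^2\geq c(1+\psi^2)^{-1}$.

(3) Let $e=h_i-t-u_i$. By \eqref{warp} and (2), $S=\Box e$ satisfies $0\leq S\leq C\min\{1,R\}$. Fix $(x,t)$. For a function $\varphi$ on space-time, let $P_\tau\varphi$ denote the heat flow, at time $t$, of $\varphi(\cdot,t-\tau)$. We evaluate at $x$ throughout.

The identity $\Box|\nabla h|^2=-2|\nabla^2h|^2$ for heat solutions gives the standard bounds
\[
|\nabla P_\tau\varphi|\leq P_\tau|\nabla\varphi|,\qquad|\nabla P_\tau\varphi|^2\leq\frac{1}{2\tau}P_\tau(\varphi^2).
\]
Furthermore,
\[
-\frac{d}{d\tau}P_\tau R\geq\frac2nP_\tau(R^2)\geq\frac2n(P_\tau R)^2.
\]
This implies $P_\tau R\leq\min\{R(x,t),\frac{n}{2\tau}\}$, and then
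\[
\int_\tau^{\min\{2\tau,t\}}P_\sigma(S^2)\,d\sigma\leq C\min\{\tau,R(x,t),\tau^{-1}\}.
\]
By the Cauchy--Schwarz inequality on dyadic intervals,
\[
\int_0^t|\nabla P_\sigma S|\,d\sigma\leq C\sum_{j\in\mathbb Z}\min\{2^j,R(x,t),2^{-j}\}^{1/2}\leq CR(x,t)^{1/4}.
\]
At time $0$ we have $|\nabla e|\leq\varepsilon+C_\varepsilon R$, so $|\nabla P_te|\leq\varepsilon+C_\varepsilon R(x,t)$. Duhamel's formula finishes the proof.
\end{proof}

The matrix $(\delta_{ij}-\frac1m)$ has negative off-diagonal entries, and its principal submatrices of size $m-1$ are positive definite. By (1) and (3), we can therefore fix $r_0>0$ such that wherever $R\leq r_0$,
\begin{equation}\label{obtuse}
\begin{gathered}
\langle\nabla u_i,\nabla u_j\rangle\leq-\tfrac1{2m}\quad\text{for }i\neq j,\\
\text{and any $m-1$ of the $\nabla u_i$ are uniformly independent.}
\end{gathered}
\end{equation}

\begin{lem}\label{limits}
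Let $Y$ be a nonflat smooth pointed limit of these flows, without rescaling, at base times tending to infinity. Suppose that $\psi_i$ stays bounded at the base points for $i\in J$, and tends to infinity for $i\notin J$.
\begin{enumerate}[(1)]
\item $\Sigma(Y)$ is locally isometric to the product of $\prod_{i\in J}\Sph^{p_i}$ and a Euclidean space. In particular, $J\neq\emptyset$.
\item If $|J|\geq\max\{2,m-1\}$, then $\widetilde Y$ is the product of $\prod_{i\notin J}\RR^{p_i}$ and a solution with positive curvature operator.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{compact}, $Y$ is a $\kappa$-solution. Let $\mathcal V_i$ be the distribution tangent to the $i$-th sphere, and let $\mathcal H$ be the horizontal distribution. Their covariant derivatives are bounded by $C\sum|\nabla\psi_i|/\psi_i$, so they pass to the limit away from the singular orbits. For $i\notin J$, the limit of $\mathcal V_i$ is parallel and flat. For $i\in J$, the function $\psi_i$ and the action of $O(p_i+1)$ pass to the limit. So do all the $h_i$, after subtracting constants. Proposition \ref{estimates} and \eqref{obtuse} continue to hold for these limits.

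(1) Blow down along an axis $z$ of $Y$. On balls of radius comparable to $\sqrt{|s|}$ about $z(s)$, we have $R=O(|s|^{-1})$. By Proposition \ref{estimates}(2), for $i\in J$ the ratio $\psi_i^2/|s|$ is bounded below there, and $|\nabla\psi_i|\to0$. So all the distributions are parallel in $\Sigma(Y)$, and $\mathcal V_i$ has constant curvature $\lim|s|/\psi_i^2$. By Proposition \ref{estimates}(1), the rescaled gradients of the $h_i$ converge to parallel fields spanning $\mathcal H$. So $\mathcal H$ is flat.

If $i\in J$, then $O(p_i+1)$ maps $z$ to axes of points in a compact orbit. By Lemma \ref{merge}, it therefore moves $z(s)$ by $O(\sqrt{|s|})$. Hence $\mathcal V_i$ cannot become a Euclidean factor in the limit.

(2) At any sufficiently negative time, choose a point of $Y$ on a principal orbit where $R<r_0$. In a warped product, $\Lambda^2\mathcal V_i$ and $\mathcal V_i\wedge\mathcal V_j$ lie in eigenspaces of the curvature operator, with eigenvalues
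\[
\frac{1-|\nabla\psi_i|^2}{\psi_i^2}\qquad\text{and}\qquad-\frac{\langle\nabla\psi_i,\nabla\psi_j\rangle}{\psi_i\psi_j}.
\]
For $i,j\in J$, these are positive by Proposition \ref{estimates}(2) and \eqref{obtuse}. So the holonomy algebra contains $\mathfrak{so}(\mathcal V)$, where $\mathcal V=\bigoplus_{i\in J}\mathcal V_i$. In particular, $\mathcal V$ is tangent to a single irreducible factor.

The tangent distribution of this factor is parallel. So it contains the mean curvature vectors of the spheres, which are multiples of the $\nabla u_i$, $i\in J$. By \eqref{obtuse}, these span $\mathcal H$. The factor is not K\"ahler, since $\mathfrak{so}(\mathcal V)$ commutes with no complex structure when $\dim\mathcal V\geq3$. By (1), it is not symmetric. Hence it has full orthogonal holonomy, and its curvature operator is positive. Positivity persists at later times by the strong maximum principle.
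\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
(1) By Theorem \ref{compact} and Lemma \ref{limits}(1), there is a constant $U$, independent of $L$, such that $R\neq r_0$ on the space-time set
\[
\{t\geq U,\ \min_iu_i>U\}.
\]
Consider a point of $M_L$ at which every $f_i$ equals $L/m$. Around it, the initial metric has bounded geometry at the scale $\sqrt L$. By pseudolocality \cite[Theorem 10.3]{P1}, this point has $R\leq C/L$, and hence $u_i\geq cL$, for $t\leq cL$. The flow does exist this long, since the curvature blows up everywhere at the extinction time. Let $\Omega$ be the connected component of the displayed set which contains this point at time $U$. For large $L$, we have $R<r_0$ throughout $\Omega$.

All the $u_i$ tend to $0$ at the extinction time. So there is a last time $t_L\geq cL$ at which $\Omega$ contains a point $x_L$ with $\min_iu_i\geq2U$. At $(x_L,t_L)$, the function $\min_iu_i$ equals $2U$ and has a local maximum in space. The gradients of those $u_i$ which attain the minimum are therefore linearly dependent. By \eqref{obtuse}, we conclude that $u_i(x_L,t_L)=2U$ for every $i$.

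Let $Y$ be a limit of the flows based at $(x_L,t_L)$ as $L\to\infty$. It is nonflat by Proposition \ref{estimates}(2). Lemma \ref{limits} applies with $J=\{1,\dots,m\}$, so $Y$ has positive curvature operator.

Suppose that $Y$ is noncompact. Apply the soul construction \cite{CG} to the rays issuing from a $G$-orbit. This gives a $G$-invariant soul, which is a point. For large $L$, the manifold $M_L$ would then have an arbitrarily small orbit in a region of bounded geometry. Its center of mass would be a fixed point, and there is none.

Thus $Y$ is compact, and so it is diffeomorphic to $\Sph^n$. By Theorem \ref{main}, $\Sigma(Y)$ is simply connected. By Lemma \ref{limits}(1), it is $N\times\RR^{m-1}$.

(2) Apply (1) with one additional sphere $\Sph^{p_{m+1}}=\Sph^2$. In the resulting compact solution, choose a point $x$ at which $\psi_1=\dots=\psi_m=0$. By the Harnack inequality, the curvature is uniformly bounded for $t\leq0$. By Proposition \ref{estimates}(2), at $x$ we have $R\geq c$ and
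\[
\partial_t\log\psi_{m+1}\leq-\frac{1-|\nabla\psi_{m+1}|^2}{\psi_{m+1}^2}\leq-\frac{c}{1+\psi_{m+1}^2}.
\]
So $\psi_{m+1}(x,t)\to\infty$ as $t\to-\infty$.

Take a limit based at $(x,t_j)$, where $t_j\to-\infty$. By a diagonal argument, Lemma \ref{limits} applies to it with $J=\{1,\dots,m\}$. Its universal cover is therefore $\RR^2\times Y'$, where $Y'$ has dimension $n+1$ and bounded positive curvature operator. The flow $Y'$ exists for all future times, so it is noncompact, and hence diffeomorphic to $\RR^{n+1}$. As before, its asymptotic soliton is $N\times\RR^m$.
\end{proof}

\section{Further Remarks}

\subsection{The Universal Noncollapsing Constant}

\begin{proof}[Proof of Corollary \ref{universal}]
By Theorem \ref{main}, the asymptotic soliton of a simply connected $\kappa$-solution has the form \eqref{form} with $\Gamma$ trivial. There are only finitely many such solitons in dimension $n$. Let $\Theta_n>0$ be the least of their Gaussian densities. By Theorem \ref{asymptotic} and Lemma \ref{Sigma}(1), the reduced volume is at least $\Theta_n$ at every base point and on every scale. The last assertion of Theorem \ref{asymptotic} then gives $\kappa_n$.
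\end{proof}

For a general $\kappa$-solution $M$, the corollary gives noncollapsing with the constant $\kappa_n/|\pi_1(M)|$. Lens spaces show that some dependence on the fundamental group is necessary. It also follows from Theorem \ref{compact} that the pointed simply connected $\kappa$-solutions of dimension $n$, for all values of $\kappa$ together, form a precompact set modulo scaling.

\subsection{The Dimension of the Euclidean Factor}

Corollary \ref{iff} settles which compact factors occur, but we have not determined all the possible values of $k$ for a given factor. For a product of $m$ spheres, Theorem \ref{examples} realizes $k=m-1$ by a compact solution and $k=m$ by a noncompact one.

We expect these values to be the least possible. In a warped product with positive curvature, the gradients of the warping functions make obtuse angles with each other, and $\RR^k$ contains at most $k+1$ such vectors. We have not proved the corresponding bound for $\kappa$-solutions without symmetry.

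\end{document}
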